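\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\d{{\rm d}}\def\e{{\rm e}}\def\i{{\rm i}}
\def\sgn{\mathop{\rm sgn}}\def\Tr{\mathop{\rm Tr}}\def\Ch{\mathop{\rm Ch}}
\def\EE{{\mathbb E}}\def\PP{{\mathbb P}}\def\sC{{\mathsf C}}\def\sg{{\mathsf g}}
\def\cG{{\cal G}}\def\cT{{\cal T}}\def\cZ{{\cal Z}}\def\cW{{\cal W}}\def\cE{{\cal E}}\def\cS{{\cal S}}
\def\up{\uparrow}\def\dn{\downarrow}\def\one{{\bf 1}}

\begin{document}
\title{\bf On the Kondo temperature and the conductance\\ of a strongly interacting quantum dot}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract.}
We study a spinful level of width $\Gamma$ and charging energy $U\gg\Gamma$ between two free leads,
i.e., the symmetric Anderson model in the wide band limit. We prove that its Green-Kubo conductance
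exhibits the Kondo effect, and we locate the temperature at which this happens. Let
$T_\ast=U\e^{-\pi U/8\Gamma}$. For $T_\ast\ll T\ll U$ the conductance, in units of $2e^2/h$, is asymptotic
to $3\pi^2/(16\log^2(T/T_\ast))$. For $T\ll T_\ast$ it approaches the unitarity limit $1$, with an error
bounded by a power of the temperature. The Kondo temperature separating the two regimes equals $T_\ast$
up to a power of $U/\Gamma$. The low temperature result follows from a closed inequality for the
magnetization of the dot. The high temperature result follows from a convergent renormalization map.
\end{quote}

\section{Introduction and motivation}

The mathematical theory of transport through interacting fermionic samples relies largely on two
expansions. One is in the strength of the interaction \cite{FMU,JOP,CMP}. The other is in the coupling to
the reservoirs, at fixed positive temperature \cite{JP}. Cornean, Moldoveanu and Pillet \cite{CMP}, whose
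setting we adopt, end their paper by naming the strongly correlated regime, and the mesoscopic Kondo effect
in particular, as an open problem. This effect takes place at a temperature which is exponentially small
in the ratio of the two couplings, and neither expansion has been controlled there.

The simplest sample showing the effect is Anderson's \cite{A1}: a single level with Coulomb repulsion $U$
and width $\Gamma\ll U$. The level holds one electron and Coulomb blockade suppresses the current. What
remains is a spin, coupled antiferromagnetically to the leads with dimensionless strength
$J=8\Gamma/\pi U$ \cite{SW}. The physics literature makes three predictions.
\begin{enumerate}
\item[(i)] The effective coupling grows as the temperature decreases \cite{K,A2}. It becomes of order one
at the Kondo temperature $T_{\rm K}\sim U\sqrt J\,\e^{-1/J}$ \cite{W,Ha}.
\item[(ii)] For $T_{\rm K}\ll T\ll U$ the conductance is $3\pi^2/(16\log^2(T/T_{\rm K}))$ in units of
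$2e^2/h$ (see \cite{KNG}).
\item[(iii)] For $T\ll T_{\rm K}$ the blockade disappears and the dot becomes perfectly transparent
\cite{GR,NL}.
\end{enumerate}
These predictions come from perturbative scaling, from Wilson's numerical renormalization group and from
the Bethe ansatz \cite{An,TW}, and (iii) has been observed \cite{WF}. On the rigorous side, Hepp \cite{He}
studied perturbation theory for the s--d model. The closest result we know is due to Benfatto, Gallavotti
and Jauslin \cite{BGJ}, who derived the renormalization group flow of a hierarchical version of that model.
We are not aware of a proof of the exponent in (i), or of the law (ii), for a non-hierarchical model.

In this paper we prove (ii) and (iii), and we prove (i) up to a power of $J$. The proof has two independent
halves, which meet at the same temperature.

For low temperatures we expand in the tunneling, following Anderson and Yuval \cite{AY}. The weights are
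positive \cite{Y} and define a ferromagnetic measure on the histories of the dot. We combine the FKG
inequality with the invariance under spin rotations, which is hidden in this representation. This gives a
closed inequality for the magnetization (Lemma~\ref{key}), whose solution blows up at the predicted scale.
It is a quantitative relative of Thouless' argument for the inverse square Ising chain \cite{Th,ACCN};
see \cite{Sp} for the use of that chain in the spin-boson model. A finite temperature form of the Friedel
sum rule \cite{L} then converts screening into transparency.

For high temperatures we integrate out the leads scale by scale. We use Gram bounds as in \cite{GK} and
polymers with extraction of local parts as in \cite{BY}. Since time is one-dimensional, the cluster
expansion reduces to ordered cumulants \cite{Te}, and the dot can be kept as a matrix throughout.

Section \ref{model} describes the model and Section \ref{results} states the results. The proofs are in
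Section \ref{proofs}. Section \ref{concl} lists what remains open.

\section{The model}\label{model}

\subsection{The dot and the leads}

The sample $\cS$ is one level with annihilation operators $d_\sigma$, $\sigma\in\{\up,\dn\}$, and
$n_\sigma=d_\sigma^\ast d_\sigma$. It is attached to two semi-infinite tight-binding leads with annihilation
operators $a_{j\sigma}(x)$, $j=1,2$, $x=0,1,\ldots$ The Hamiltonian is
$$
H=H_\cS-c_{\cal R}\sum_{j,\sigma,x}\big(a_{j\sigma}^\ast(x+1)a_{j\sigma}(x)+{\rm h.c.}\big)
+\lambda\sum_{j,\sigma}\big(a_{j\sigma}^\ast(0)d_\sigma+{\rm h.c.}\big),
\qquad H_\cS=U(n_\up-\tfrac12)(n_\dn-\tfrac12),
$$
with $U>0$. This is an instance of the model of \cite{CMP}. It generates a dynamics $\alpha^t$ on the CAR
algebra. We write $\langle\,\cdot\,\rangle$ for its unique KMS state at temperature $T=1/\beta>0$ and zero
chemical potential \cite{BR}.

The dot has four states. The two singly occupied ones, $\up$ and $\dn$, carry a spin ${\bf S}$, and we denote
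the projection on them by $P$. The empty and doubly occupied states, with projection $Q$, lie $U/2$ higher.

\subsection{The conductance}

The current through the dot is
$I=\frac{\i\lambda}2\sum_\sigma\big((a_{1\sigma}(0)-a_{2\sigma}(0))^\ast d_\sigma-{\rm h.c.}\big)$.
The conductance is given by the Green-Kubo formula. We measure it in units of $2e^2/h=1/\pi$ and take the
wide band limit $c_{\cal R}\to\infty$ at fixed level width $\Gamma=2\lambda^2/c_{\cal R}$:
\begin{equation}\label{Gdef}
\cG(T)=\pi\lim_{c_{\cal R}\to\infty}\lim_{\delta\downarrow0}\int_0^\infty\e^{-\delta t}\int_0^\beta
\langle\alpha^t(I)\alpha^{\i\theta}(I)\rangle\,\d\theta\,\d t .
\end{equation}
The inner limit is the long time average of the linear response to a bias in the partition-free scenario
(see Remark 6 in Section 3.1 of \cite{CMP}). By Lemma \ref{kubo} below, both limits exist and
$0\le\cG\le1$. We set
$$
J=\frac{8\Gamma}{\pi U},\qquad T_\ast=U\e^{-1/J}.
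$$

\section{Results}\label{results}

There are absolute constants $J_0,p,c,C>0$ such that the following holds for $0<J\le J_0$.

\subsection{The unitarity limit}

\begin{theorem}\label{low}
For $0<T\le J^pT_\ast$,
$$
0\le1-\cG(T)\le C\left(\frac T{J^pT_\ast}\right)^{c}.
$$
\end{theorem}

\subsection{The logarithmic regime}

\begin{theorem}\label{high}
Let $J^{-p}T_\ast\le T\le J^pU$.
\begin{enumerate}
\item[{\rm(1)}] $\cG(T)\le C/\log^2(T/T_\ast)$.
\item[{\rm(2)}] If $J\to0$ and $T$ varies in this range so that $\log(T/T_\ast)/\log(1/J)\to\infty$, then
$$
\cG(T)\log^2(T/T_\ast)\to\frac{3\pi^2}{16}.
$$
\end{enumerate}
\end{theorem}

\noindent{\bf Remark.} At the upper end of the range, Part (2) reduces to the cotunneling conductance
$12\Gamma^2/U^2$. Lower down it sums the leading logarithms of all orders in the tunneling.

\subsection{The Kondo temperature}

The two theorems immediately give the following.

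\begin{corollary}
The temperature $T_{\rm K}=\inf\{T>0\,|\,\cG(T)\le1/2\}$ satisfies
$$
\log\frac U{T_{\rm K}}=\frac{\pi U}{8\Gamma}+{\cal O}\Big(\log\frac U\Gamma\Big)
$$
as $U/\Gamma\to\infty$. Moreover, for fixed $\theta$ and $J\to0$,
$$
\cG(U\e^{-\theta/J})\sim\frac{3\pi^2}{16}\Big(\frac J{1-\theta}\Big)^2\quad\text{if }0<\theta<1,
\qquad
\cG(U\e^{-\theta/J})\to1\quad\text{if }\theta>1 .
$$
\end{corollary}

\section{Proofs}\label{proofs}

\subsection{Preliminaries}

We write $\gamma=\Gamma/\pi$ and $f(E)=(1+\e^{\beta E})^{-1}$. The letter $\omega$ denotes a Matsubara
frequency, $\omega\in\pi T(2{\mathbb Z}+1)$. The constants $C,c$ may change from line to line.

Let $\Delta(\omega)$ be a bounded function with $\i\omega+\Delta(\omega)\ne0$. The {\sl model with
hybridization $\Delta$} is the Gaussian Grassmann integral which has, for each spin, the covariance
$$
G_\Delta(\tau)=T\sum_\omega\frac{\e^{-\i\omega\tau}}{-\i\omega-\Delta(\omega)}
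\qquad\text{(symmetric summation),}
$$
perturbed by $U\int_0^\beta\bar d_\up d_\up\bar d_\dn d_\dn\,\d\tau$ and expanded in powers of $U$.
The function $G_\Delta$ is a sum of two terms. The first is the propagator of an isolated level, whose
minors are averages of products of $d,d^\ast$ and hence bounded by $1$. The second has summable Fourier
coefficients, so Gram's inequality applies to it. The $k\times k$ minors of $G_\Delta$ are therefore
bounded by $C^k$, with $C$ depending on $\beta$ and $\Delta$. It follows that the series converge for all
$U$, and that their sums are continuous under bounded pointwise convergence of $\Delta$.

Let $\mu$ be the probability measure defined by
$\langle\{\alpha^t(d_\up),d_\up^\ast\}\rangle=\int\e^{-\i tE}\mu(\d E)$, and put
$\hat G(z)=\int(E-z)^{-1}\mu(\d E)$. By the perturbation expansion of KMS states \cite{BR}, the numbers
$\hat G(\i\omega)$ are the Fourier coefficients of the two-point function in the model with hybridization
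$\Delta(\omega)=\tilde\Delta(\i\omega)$, where
$$
\tilde\Delta(z)=2\lambda^2\int\frac{\rho(E)\,\d E}{E-z},\qquad
\rho(E)=\frac{(4c_{\cal R}^2-E^2)_+^{1/2}}{2\pi c_{\cal R}^2}.
$$
In the wide band limit $\Delta(\omega)\to\i\Gamma\sgn\omega$ boundedly. The normalized partition functions
are at least $\e^{-\beta U/4}$, so $\hat G(\i\omega)$ converges. A locally uniform limit of Herglotz
functions is determined by its values at the positive Matsubara points, which violate the Blaschke
condition. Hence $\hat G$ converges in the upper half-plane and $\mu$ converges vaguely. After the next
proof, $\hat G$ denotes the limit.

\begin{lemma}\label{kubo}
The limits in \eqref{Gdef} exist. There is an even function $\cT:{\mathbb R}\to[0,1]$, depending on $T$,
such that in the wide band limit
$$
\cG=\int(-f'(E))\,\cT(E)\,\d E,\qquad\Gamma\hat G(z)=\frac1\pi\int\frac{\cT(E)}{E-z}\,\d E .
$$
The number $\vartheta=-\i\Gamma\hat G(\i\pi T)$ lies in $[0,1]$, and
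\begin{equation}\label{theta}
\cG\le\frac{\pi^2}4\,\vartheta,\qquad 1-\cG\le\frac{\pi^2}4(1-\vartheta).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} The odd combination of the two leads is decoupled from the rest of the system, and the
KMS state factorizes accordingly. Since $I$ is bilinear in this combination and in $d$,
$$
\langle\alpha^t(I)I\rangle=\lambda^2\iint\Big[f(E')(1-f(E))\e^{\i t(E'-E)}
+f(E)(1-f(E'))\e^{\i t(E-E')}\Big]\rho(E')\,\d E'\,\mu(\d E).
$$
This function has a continuous spectral density. The limit $\delta\downarrow0$ therefore exists and equals
$2\pi\lambda^2\int(-f')\rho\,\d\mu$, as in \cite{MW}. Also $2\pi\lambda^2\rho(E)\to\Gamma$, boundedly and
locally uniformly. So $\cG=\pi\Gamma\int(-f')\,\d\mu$ with the limiting measure $\mu$.

Equip the odd elements of the algebra with the inner product $\langle\{A^\ast,B\}\rangle$. The dynamics is
unitary for it. Its generator maps the annihilation operators of the leads into the span of these operators
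and of the $d_\sigma$. The Schur complement formula then gives
${\rm Im}(-1/\hat G(z))\ge{\rm Im}\,\tilde\Delta(z)$ for ${\rm Im}\,z>0$. In the limit
$|\hat G|\le1/\Gamma$, so $\pi\Gamma\mu$ has a density $\cT\le1$. This density is even by particle-hole
symmetry. Finally, $\vartheta$ is the integral of $\cT$ against the probability density
$T/(E^2+\pi^2T^2)$, and $-f'$ is at most $\pi^2/4$ times this density.\hfill$\square$

\medskip
We shall represent the leads by Grassmann fields $\psi_\sigma(\tau),\bar\psi_\sigma(\tau)$, antiperiodic in
$\tau$ and anticommuting with $d,d^\ast$. We denote by $\EE_\sC$ the Gaussian integral in which
$\psi_\sigma(\tau)\bar\psi_\sigma(\tau')$ has expectation $\sC(\tau-\tau')$. In time-ordered products, later
factors stand to the left.

\subsection{A ferromagnetic path measure}

Here $\sC(\tau)=\pi T/\sin(\pi T\tau)$ and $D=1/|\sC|$. Cut the circle ${\mathbb R}/\beta{\mathbb Z}$ into
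$2N$ cells of length $\epsilon$, and call their endpoints alternately creation and annihilation points.
Put $\zeta=2\epsilon\sqrt\gamma$. Form the time-ordered product of
\begin{itemize}
\item a factor $\e^{-\epsilon H_\cS}$ for each cell,
\item a factor $\exp(-\zeta\sum_\sigma d^\ast_\sigma\psi_\sigma(\tau))$ for each creation point $\tau$,
\item a factor $\exp(-\zeta\sum_\sigma\bar\psi_\sigma(\tau)d_\sigma)$ for each annihilation point $\tau$.
\end{itemize}
Take the trace, apply $\EE_\sC$ and expand. The result is a sum over $\{0,1\}$-valued paths
$n_\up(\tau),n_\dn(\tau)$ which jump up only at creation points and down only at annihilation points.
By Cauchy's determinant formula, a path $n_\sigma$ with $k$ jumps $e_i=\pm1$ at times $\tau_i$ contributes
\begin{equation}\label{weight}
\zeta^k\prod_{i<j}D(\tau_i-\tau_j)^{e_ie_j},
\end{equation}
and the two paths are coupled by $\exp(-U\int(n_\up-\frac12)(n_\dn-\frac12)\,\d\tau)$. The sign in
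\eqref{weight} is positive. Indeed, it does not change when the jump times are moved without crossing, and
when the occupied intervals are very short the determinant is dominated by a product of positive factors.
We denote the resulting probability measure and its expectation by $\PP_N$ and $\EE_N$.

Set $s_1=2n_\up-1$, $s_2=1-2n_\dn$ and ${\sf m}=(s_1+s_2)/2=n_\up-n_\dn$. The measure has three symmetries:
\begin{enumerate}
\item[(S1)] spin reversal, $(s_1,s_2)\mapsto(-s_2,-s_1)$;
\item[(S2)] the exchange of $s_1$ and $s_2$, combined with a shift by one cell;
\item[(S3)] the reflection of time about the midpoint of a cell.
\end{enumerate}

The logarithm of \eqref{weight} is a quadratic form in the values of $n_\sigma$ on the cells. Since
$(\log D)''=-D^{-2}$, two non-adjacent cells interact with the coefficient $\iint D(\tau-\tau')^{-2}>0$,
the integral being over these cells. For adjacent cells the coefficient is
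$\log(D(\epsilon)^2/\zeta^2D(2\epsilon))$, which is positive for large $N$. The two paths are coupled by
$\exp(\frac U4\int s_1s_2)$, and the allowed configurations are closed under pointwise maximum and minimum.
Thus $\PP_N$ is log-supermodular in $(s_1,s_2)$. By Holley's inequality \cite{Ho}, in the form allowing zero
weights \cite{AD}, the conditional law of any set of variables is stochastically increasing in the values of
the others. We call this property {\sl monotonicity}.

If the other path is absent or frozen, $n_\sigma$ is described by a Gaussian Grassmann integral, with
two-point function
\begin{equation}\label{gauss}
\sg+\sg\Delta(1-\sg\Delta)^{-1}\sg .
\end{equation}
Here $\sg$ is the propagator of the isolated level, and $\Delta$ is the operator with kernel $\gamma\sC$ from
annihilation to creation points, each point having weight $2\epsilon$. The symbol of $\Delta$ is
$\i\Gamma\sgn\omega$ for $|\omega|<\pi/2\epsilon$, so $\|\Delta\|=\Gamma$.

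Write $\bar s_1=\beta^{-1}\int_0^\beta s_1\,\d\tau$.

\begin{lemma}\label{friedel}
$1-\vartheta=\lim_{N\to\infty}\EE_N\sin^2(\pi\bar s_1/2)$.
\end{lemma}

\noindent{\bf Proof.} For $U=0$ the symbol of $1-\sg\Delta$ is $1+\Gamma\epsilon/|\sin\omega\epsilon|$. The
Fourier coefficients of the second term in \eqref{gauss} are ${\cal O}(\omega^{-2})$ uniformly in $N$, and
\eqref{gauss} converges to $G_\Delta$ with $\Delta=\i\Gamma\sgn\omega$. So all moments of the paths converge.
The paths are bounded, so we can expand in $U$ and in $b\in{\mathbb C}$ and use dominated convergence.
We find that $\lim_N\EE_N\exp(-b\beta\bar s_1/2)$ is the factor by which the partition function of the wide
band model changes when $-\i\omega$ is replaced by $-\i\omega+b$ for spin up. This factor includes the
Gaussian determinant, understood as a symmetric product over $\omega$.

Take $b=2\pi\i T$ and relabel the spin up frequencies by $\omega'=\omega-2\pi T$. The interaction is
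unchanged. The inverse covariance becomes $-\i\omega'-\i\Gamma\sgn(\omega'+2\pi T)$. It differs from the
original one only at $\omega'=-\pi T$, where $\Delta$ has increased by $2\i\Gamma$. A Grassmann integral is
affine in such a rank one change, which multiplies it by $1-2\i\Gamma\hat G(-\i\pi T)=1-2\vartheta$. The
relabeling also replaces the highest frequency of the symmetric product by a new lowest one, which gives a
factor $-1$ in the limit. (If $\Gamma=\pi T$, argue by continuity.) Hence
$\lim_N\EE_N\e^{-\i\pi\bar s_1}=2\vartheta-1$.\hfill$\square$

\subsection{Proof of Theorem \ref{low}}

Let $x$ be the midpoint of a cell and $r\le\beta/4$. Let $\Lambda_r$ be the arc formed by the cells with
midpoints within distance $r$ of $x$. Let $\PP^+$ be the measure $\PP_N$ conditioned on the dot being in the
state $\up$, i.e., $s_1=s_2=1$, outside $\Lambda_r$. Put
$$
m_N(r)=\EE^+{\sf m}(x),\qquad w(r)=\liminf_{N\to\infty}\,(1-m_N(r)).
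$$
By (S2), $m_N(r)$ does not depend on $x$. By monotonicity and (S1), it is non-negative and non-increasing
in $r$.

\begin{lemma}\label{key}
For small $J$ and $r\le\beta/4$, with $q(r)=\big(\frac J4(1-\e^{-Ur/2})-CJ^2\big)_+$,
\begin{equation}\label{closed}
\frac1{1-w(r)}\ge1+2q(r)+4\sinh\left(\frac12\int_0^{r/4}\!\!\int_0^{r/4}
\frac{w(t)w(t')}{(t+t')^2}\,\d t\,\d t'\right).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Write $m=m_N(r)$, and let $\PP^+(0)$ and $\PP^+(-)$ be the probabilities of
${\sf m}(x)=0$ and ${\sf m}(x)=-1$. Then $1-m=\PP^+(0)+2\PP^+(-)$. We bound the two terms from below.

\medskip\noindent{\it Step 1: charge fluctuations.}
Freeze $s_1\equiv1$. Then $n_\dn$ is described by \eqref{gauss} on $\Lambda_r$, with
$\sg(\tau)=\e^{-U\tau/2}1_{\tau>0}$. Up to errors vanishing as $N\to\infty$, one has $\|\sg\|\le2/U$, and the
functions $\sg(x-\cdot)$ and $\sg(\cdot-x)$ have norm at most $U^{-1/2}$. The terms of order two and higher in
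$\Delta$ thus contribute ${\cal O}(J^2)$ to the mean of $n_\dn(x)$. The first order term is a Riemann sum for
$$
\gamma\int_0^r\!\!\int_0^r\frac{\e^{-U(t+t')/2}}{D(t+t')}\,\d t\,\d t'
\ge\gamma\int_0^r\e^{-Ut/2}\,\d t=\frac J4(1-\e^{-Ur/2}).
$$
By monotonicity, given any path $s_1$, the probability of $s_2(x)=-1$ is at least $q_N$, where $q_N\ge0$ and
$\liminf q_N\ge q(r)$. By (S2) the same holds with $s_1$ and $s_2$ exchanged. Therefore
\begin{equation}\label{P0}
\PP^+(0)\ge q_N\big(\PP^+(s_1(x)=1)+\PP^+(s_2(x)=1)\big)=q_N(1+m)\ge2q_Nm .
\end{equation}

\noindent{\it Step 2: splitting the arc.}
The central cell cuts $\Lambda_r$ into two half arcs. Put $\xi=1-{\sf m}$ and $\eta=n_\up+n_\dn-1$, so that
$|\eta|\le\xi$. Regard these as functions of the distance $t$ from $x$, written $(\xi,\eta)$ on the left half
and $(\xi',\eta')$ on the right half. Let $\EE$ denote the expectation in which the two halves are
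independent, each conditioned to be in the state $\up$ outside itself. By (S3) they are identically
distributed. Define
$$
X=\frac12\iint\frac{\xi(t)\xi'(t')}{D(t+t')^2}\,\d t\,\d t',\qquad
X_{\rm c}=\frac12\iint\frac{\eta(t)\eta'(t')}{D(t+t')^2}\,\d t\,\d t',\qquad|X_{\rm c}|\le X .
$$
Suppose that ${\sf m}(x)=1$, and let $\nu_\up=n_\up-1$, $\nu_\dn=n_\dn$. Integrating by parts twice, the factors
in \eqref{weight} which couple the two halves multiply to
$\exp\sum_\sigma\iint\nu_\sigma\nu'_\sigma D^{-2}=\e^{X_{\rm c}+X}$. Let $Z_\pm$ be the total weight of the paths
with ${\sf m}(x)=\pm1$, and $Z$ that of all paths. In a common normalization,
$$
Z_+=\EE\,\e^{X_{\rm c}+X},\qquad Z_+-Z_-=mZ .
$$

\noindent{\it Step 3: rotation invariance.}
Insert a component $S^a$ of the spin at $x$ in the time-ordered product over $\Lambda_r$, and apply $\EE_\sC$.
This gives operators $O^a$ on the dot, and $mZ=2\langle\up|O^3|\up\rangle$. The product and $\EE_\sC$ are
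invariant under simultaneous spin rotations of $d$ and $\psi$. So the $O^a$ form a vector operator, which on
the range of $P$ is a multiple of ${\bf S}$. Hence
$$
mZ=\langle\up|(O^1+\i O^2)|\dn\rangle .
$$
Expand the right-hand side in paths. These are the paths contributing to $Z_+$, with $n_\up$ and $n_\dn$
exchanged on the left half. Cauchy's formula still gives the modulus of their weights. The exchange preserves
the weight of the left half, preserves $\eta$ and reverses $\nu_\dn-\nu_\up=\xi$. Therefore
$mZ\le\EE\,\e^{X_{\rm c}-X}$. This has two consequences:
\begin{equation}\label{two}
mZ\le1,\qquad Z_-\ge2\,\EE\big[\e^{X_{\rm c}}\sinh X\big].
\end{equation}
The kernel $D(t+t')^{-2}$ is positive semidefinite, because
$D(t)^{-2}=\int_0^\infty E\,(\e^{-Et}+\e^{-E(\beta-t)})(1-\e^{-\beta E})^{-1}\d E$. As the halves are
independent and identically distributed, $\EE[X^kX_{\rm c}^l]$ is the squared norm of the mean of
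$\xi^{\otimes k}\otimes\eta^{\otimes l}$, hence non-negative. Expanding the exponential and using Jensen's
inequality, we get $\EE[\e^{X_{\rm c}}\sinh X]\ge\EE\sinh X\ge\sinh\EE X$. Thus \eqref{two} gives
$\PP^+(-)\ge2m\sinh\EE X$. With \eqref{P0},
$$
1-m\ge m\,(2q_N+4\sinh\EE X).
$$

\noindent{\it Step 4: closing the inequality.}
By independence, $\EE X$ involves only $\EE\xi(t)\,\EE\xi'(t')$. For $4\epsilon\le t\le r/2$, the arc of radius
$t/2$ around the cell at distance $t$ lies in the half arc. Monotonicity gives $\EE\xi(t)\ge1-m_N(t/2)$. Using
$D(t)\le t$ and Fatou's lemma, and rescaling $t,t'$ by $2$, we obtain \eqref{closed}.\hfill$\square$

\medskip
We now solve \eqref{closed}. Let $r_0=2U^{-1}\log(1/J)$. For $r\ge r_0$ one has $2q(r)\ge y_0:=J/2-CJ^2$.
Put $Y(r)=\int_{r_0}^rw(t)^2\,\d t/t$. Since $w$ is non-decreasing, the double integral in \eqref{closed} is
at least
$$
2\int_0^{r/4}w(t)^2\Big(\frac1{2t}-\frac1{t+r/4}\Big)\d t\ge Y(r)-Cw(r)^2 .
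$$
With $y=y_0+2Y$, we get $w/(1-w)\ge y-Cw^2$. Hence there is $C_1\ge1$ such that $w\ge y-C_1y^2$ as long as
$y\le y_1:=1/2C_1$. In this range
$$
r\,\frac{\d y}{\d r}=2w^2\ge2y^2(1-C_1y)^2,\qquad\text{so that}\qquad
\log\frac r{r_0}\le\frac1{2y_0}+C\log\frac1{y_0}\le\frac1J+C\log\frac1J .
$$
Consequently there is a constant $p_1$ such that $r_1=J^{-p_1}/T_\ast$ satisfies $w(r_1)\ge y_1/2$ whenever
$r_1\le\beta/4$. For $r_1\le r\le\beta/4$ it follows that $Y(r)\ge\frac14y_1^2\log(r/r_1)$, and \eqref{closed}
gives
\begin{equation}\label{decay}
\limsup_{N\to\infty}m_N(r)\le C(r_1/r)^c .
\end{equation}

Consider two adjacent cells, and condition on the configuration outside the union of the two arcs of radius
$r$ centered on them. By monotonicity, (S1) and (S2), the conditional mean of the average of $s_1$ over these
two cells lies in $[-m_N(r),m_N(r)]$. Therefore $\limsup_N\EE_N\bar s_1^{\,2}\le C(r_1/r)^c+Cr/\beta$.
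Take $p\ge p_1+1$ and $T\le J^pT_\ast$, so that $16r_1\le\beta$, and choose $r=(r_1\beta)^{1/2}$. By
\eqref{theta} and Lemma \ref{friedel},
$$
1-\cG\le\frac{\pi^4}{16}\limsup_{N\to\infty}\EE_N\bar s_1^{\,2}\le C(r_1T)^{c}.
$$
This proves Theorem \ref{low}.

\subsection{A renormalization map}

We now use a different regularization. Fix a smooth even function $\chi$, equal to $1$ on
$[-\frac12,\frac12]$ and vanishing outside $(-1,1)$. For $0<a<b\le\infty$ put
$$
\sC_{a,b}(\tau)=\frac{\chi(\tau/b)-\chi(\tau/a)}\tau .
$$
On a circle we use its antiperiodic sum over images. From now on $\EE_\sC F$ denotes the convolution of $F$
with the Gaussian integral, which is again a function of the fields. Let
$V_1(\tau)=\sum_\sigma(\bar\psi_\sigma(\tau)d_\sigma+d_\sigma^\ast\psi_\sigma(\tau))$, and let $Z(\psi)$ be
$\EE_{\sC_{a,\infty}}$ applied to the trace of the time-ordered exponential of
$-\int_0^\beta(H_\cS+\sqrt\gamma\,V_1)\,\d\tau$.

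This is the model with hybridization $\gamma\hat\sC_{a,\infty}(\omega)$, which tends boundedly to
$\i\Gamma\sgn\omega$ as $a\to0$. The quadratic part of $Z(\psi)/Z(0)$ is $\gamma\iint\bar\psi\,G\,\psi$, where
$G$ is the two-point function of that model. It thus suffices to estimate this quadratic part uniformly in $a$.

Everything below is invariant under spin rotations. It is also invariant under the charge $SU(2)$ group,
obtained by conjugating spin rotations with the particle-hole transformation of spin down. The latter
transformation is itself a symmetry when $U=0$, and it reverses $\Pi=Q-P$.

\medskip\noindent{\bf Activities.}
We consider series $F$ in the fields and their first derivatives, of even total parity, whose coefficients are
matrix-valued measures in the time arguments. Let $\|F\|_h=\sum_kh^k|F_k|$, where $|F_k|$ is the total
variation of the coefficient of degree $k$, minimized over representations of $F$. This norm is
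submultiplicative. One has $|\hat\sC_{1,L}(\omega)|\le C(1+\omega^2)^{-2}$ uniformly in $1<L\le\infty$. So by
Gram's inequality we can fix $h\ge1$ such that, on the line and on circles of length at least $1$,
\begin{equation}\label{gram}
\|\EE_{z\sC_{1,L}}F\|_{h'}\le\|F\|_{2h'}\qquad\text{for }|z|\le(h'/h)^2 .
\end{equation}

An {\sl activity} is a measure $K(\d t)$ on $[0,\infty)$ with values in such series, the fields in $K(\d t)$
being located in $[0,t]$. Its norm is $\|K\|=\int\e^{\kappa t}\|K(\d t)\|_{2h'}$, where $\kappa>0$ and $h'\ge h$
will be specified. A {\sl point activity} is one supported at $t=0$. The concatenation $K\ast K'$ is $K$
followed immediately by the translate of $K'$, and $\|K\ast K'\|\le\|K\|\,\|K'\|$. Let $\cZ_\beta(K)$ be the sum,
over all finite collections of non-overlapping arcs on the circle of length $\beta$, of the trace of the
time-ordered product of translates of $K$ placed on these arcs. The initial points are integrated with
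Lebesgue measure. This is consistent with cyclicity because the fields are antiperiodic. For a point activity,
$\cZ_\beta(K)$ is the trace of a time-ordered exponential.

We maintain a representation
\begin{equation}\label{rep}
Z={\rm const}\cdot\EE_{\sC_{1,\infty}}\big[\cZ_\beta(K)+\cW\big],
\end{equation}
where $\beta$ and the fields are measured in the current unit of time. Fix $L\ge4$, and let $\beta>L$ and $K$ be
small. One step consists of three moves.

\medskip\noindent{\bf (I) Integration.}
Write $\sC_{1,\infty}=\sC_{1,L}+\sC_{L,\infty}$. Let $\one$ be the activity $\d t$ on $[0,L]$, let
$\Ch(K)=K+K\ast\one\ast K+\cdots$, and put
$$
K^{\rm I}=-\Ch\big(-\EE_{\sC_{1,L}}\Ch(K)\big).
$$
Cut each collection of arcs at the gaps longer than $L$. The integration factorizes over the resulting chains,
since $\sC_{1,L}$ has range $L$. Next write the constraint on each gap between chains as
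$1-1_{{\rm gap}\le L}$, expand, and cut at the gaps carrying a $1$. This shows that
$\EE_{\sC_{1,L}}\cZ_\beta(K)$ equals $\cZ_\beta(K^{\rm I})$, up to the terms in which one of the two cuttings
makes no cut. Note that $K^{\rm I}=K$ if the covariance is replaced by $0$.

\medskip\noindent{\bf (II) Extraction.}
Suppose that $K^{\rm I}=K_{\rm loc}+K_{\rm irr}$, where the fields in $K_{\rm loc}(\d t)$ are located at $0$ and
its field-independent part is a scalar. Let $K_{\rm pt}$ be the point activity $\int K_{\rm loc}(\d t)$, and let
$A(\d t)=K_{\rm loc}((t,\infty))\,\d t$. If the next arc starts at distance $t$, then $K_{\rm loc}$ contributes
$K_{\rm loc}([0,t])=K_{\rm pt}-K_{\rm loc}((t,\infty))$. Expand, and attach each run of factors $A$ to the
activity which follows it. Up to the terms made of factors $A$ only, this replaces $K^{\rm I}$ by
$$
K^{\rm II}=\sum_{k\ge0}(-A)^{\ast k}\ast(K_{\rm irr}+K_{\rm pt}).
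$$
The field-independent part $\cE$ of $K_{\rm pt}$ exponentiates in the gaps. Hence
$\cZ_\beta(K^{\rm II})=\e^{\cE\beta}\cZ_\beta(K^{\rm III})$ with
$K^{\rm III}(\d t)=\e^{-\cE t}(K^{\rm II}-\cE\delta_0)(\d t)$.

\medskip\noindent{\bf (III) Rescaling.}
Multiply the unit of time by $L$. Then $\sC_{L,\infty}$ becomes $\sC_{1,\infty}$ and $\beta$ becomes $\beta/L$.
The activity acquires a factor $L$, and further factors $L^{-1/2}$ per field and $L^{-1}$ per derivative.

\medskip
After (I) and (II), the activities are estimated with $h'$ and $\kappa/2$ in place of $2h'$ and $\kappa$. The
rescaling restores the original parameters.

The terms left over in (I) and (II) are added to $\cW$. Each of them is a chain of length at least $\beta-L$.
Let $K_\circ$ be the restriction of $K$ to $t>0$. The exponential weight in the norm shows that the new remainder
$\cW_+$ satisfies
\begin{equation}\label{wrap}
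\|\cW_+\|\le|\e^{-\cE\beta}|\Big(\|\cW\|+C_L\e^{-\kappa\beta/3}\big(\|K_\circ\|+\|K\|^2\big)\Big),
\end{equation}
where $\|\cW\|$ stands for $\|\cW\|_{2h'}$.

We first apply this map at times shorter than $1/U$. Put
$V=-\frac12\,{\bf S}\cdot\bar\psi(0)\boldsymbol\sigma\psi(0)$, a point activity on the range of $P$. Here
$\boldsymbol\sigma$ denotes the Pauli matrices. For an activity on that range, only even degrees occur. We
define $K_{\rm loc}(\d t)$ by keeping the degrees $0$ and $2$, moving all fields to $0$ and dropping the terms
with derivatives. The two $SU(2)$ symmetries force
\begin{equation}\label{loc}
K_{\rm loc}(\d t)=e(\d t)+u(\d t)V
\end{equation}
with scalar measures $e$ and $u$. We call $u=\int u(\d t)$ the {\sl coupling} of $K$. We write $K=uV+R$, and we
put $\varrho=\|R\|$ and $\varrho'=\|R^{\ge4}\|$, where $R^{\ge k}$ is the part of degree at least $k$.

\begin{lemma}\label{uv}
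There are constants $v_0,\kappa>0$ with the following property. Let $\ell_0=v_0/U$ and
$a\in\ell_04^{-\mathbb N}$. Let $J$ be small and $\beta_0=\beta/\ell_0$ be large. Then \eqref{rep} holds in the
unit $\ell_0$ with an activity on the range of $P$ which satisfies, for $h'=h$ and uniformly in $a$,
$$
u_0=J+{\cal O}(J^2),\qquad\varrho_0\le CJ,\qquad\varrho_0'\le CJ^2,\qquad\|\cW_0\|\le C\e^{-\kappa\beta_0/4}.
$$
\end{lemma}

\noindent{\bf Proof.}
{\it Short times.} Take $L=4$ and, for now, $\kappa=1$. In the unit $\ell$ put $g=(\gamma\ell)^{1/2}$ and
$v=U\ell$, and use the norm with $h'=\varepsilon_0/g$. Write the activity as
$$
K=-\tfrac v4\Pi-gV_1+R .
$$
Initially $\ell=a$ and $R=0$. By symmetry, the field-independent part of $R$ has the form
$R_{\rm s}+R_\Pi\Pi$ with scalar measures $R_{\rm s},R_\Pi$. We fix $\varepsilon_0$ and $v_0$ small, allow $U$ to
be complex with $|v|\le v_0$, and claim that for small $g$
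\begin{equation}\label{uvind}
\|R_{\rm s}\|\le g^2,\qquad\|R_\Pi\|\le C_2g^2|v|,\qquad\|R^{\ge1}\|\le C_2g^2 .
\end{equation}

Under \eqref{uvind}, $K$ is small. Multiply the covariance in (I) by $z$. By \eqref{gram}, $K^{\rm I}$ is
analytic and bounded for $|z|\le(h'/h)^2$, and it equals $K$ at $z=0$. By Schwarz's lemma,
$K^{\rm I}-K={\cal O}(g^2)$. In (II) take for $K_{\rm loc}$ the scalar field-independent part of $K^{\rm I}$.
Then $A$ and $\cE$ are ${\cal O}(g^2)$. So $K^{\rm III}=K-R_{\rm s}+\delta K$ with $\|\delta K\|\le Cg^2$, and the
scalar field-independent part of $\delta K$ is ${\cal O}(g^4)$. The coefficient of $\Pi$ in the field-independent
part of $\delta K$ is analytic in $v$ and vanishes at $v=0$ by symmetry. By Schwarz's lemma again it is bounded
by $Cg^2|v|$.

Rescaling multiplies both $g^2$ and $v$ by $4$. Taking the change of $h'$ into account, it multiplies the norm
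of a term of degree $k$ by at most $4\cdot2^{-k}$. Hence \eqref{uvind} is reproduced if $C_2\ge C$.

We stop at $\ell=\ell_0$, where $v=v_0$ and $g^2=v_0J/8$. In the norm with $h'=h$, \eqref{uvind} says that
$\|R^{\ge k}\|\le Cg^{2+k}$ for $k\le4$. Since $\cE={\cal O}(J)$ at each step and the lengths of the circle
decrease geometrically, \eqref{wrap} gives $\|\cW\|\le C\e^{-\beta_0/4}$.

\medskip\noindent{\it Elimination of the charged states.}
We have $-\frac{v_0}4\Pi=\frac{v_0}4-\frac{v_0}2Q$. Remove the constant as in (II), which can only decrease the
norms of $R$ and $\cW$. The term $-\frac{v_0}2Q$ exponentiates to $P+Q\e^{-v_0t/2}$ in a gap of length $t$.
Cut at the gaps carrying $P$. With $K_1=-gV_1+R$ and ${\cal Q}(\d t)=Q\e^{-v_0t/2}\d t$, the new activity is
$$
P\,(K_1+K_1\ast{\cal Q}\ast K_1+\cdots)\,P .
$$
The series converges in the norm with $\kappa=v_0/4$. The terms without a cut are
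${\cal O}(\e^{-\kappa\beta_0/2})$ and go into $\cW$.

Since $PV_1P=0$, the part of degree $0$ is ${\cal O}(g^2)$ and the part of degree at least $4$ is
${\cal O}(g^4)$. The part of degree $2$ is $g^2PV_1\ast{\cal Q}\ast V_1P+{\cal O}(g^4)$. With all fields at $0$,
$$
PV_1V_1P=\sum_{\sigma,\sigma'}\bar\psi_\sigma\psi_{\sigma'}\,
P(\delta_{\sigma\sigma'}-2d^\ast_{\sigma'}d_\sigma)P=4V .
$$
Hence $u_0=8g^2/v_0+{\cal O}(g^4)=J+{\cal O}(J^2)$.\hfill$\square$

\medskip
From now on $h'=h$, $\kappa$ is as in Lemma \ref{uv}, and (II) is performed with \eqref{loc}. Constants called
$C$ do not depend on $L$.

\begin{lemma}\label{step}
Let $\varepsilon=(|u|+\varrho)(u^2+\varrho)$. If $|u|+\varrho$ is small enough, depending on $L$, then one step
gives $|\cE|\le C_L(u^2+\varrho)$ and
\begin{gather*}
|u_+-u-u^2\log L|\le C\varrho'+C_L\varepsilon,\\
\varrho_+\le\frac CL\varrho+C_L(u^2+\varepsilon),\qquad
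\varrho'_+\le\frac CL\varrho'+C_L\varepsilon .
\end{gather*}
\end{lemma}

\noindent{\bf Proof.} Write $\EE=\EE_{\sC_{1,L}}$. Since $\EE V=V$,
$$
K^{\rm I}=uV+\EE R+u^2B+{\cal O}_L(\varepsilon),\qquad B=\EE(V\ast\one\ast V)-V\ast\one\ast V .
$$
The activity $B$ has degree at most $2$. Its quadratic part is
\begin{equation}\label{B}
\frac14\sum_{a,b}S^aS^b\Big(\bar\psi(t)\sigma^a\sigma^b\psi(0)-\bar\psi(0)\sigma^b\sigma^a\psi(t)\Big)
\sC_{1,L}(t)\,\d t .
\end{equation}
With the fields moved to $0$ this becomes $V\sC_{1,L}(t)\,\d t$, and $\int_0^\infty\sC_{1,L}(t)\,\d t=\log L$.
The coupling of $R$ vanishes, so the coupling of $\EE R$ comes from $R^{\ge4}$ and is bounded by $C\varrho'$.

Both $A$ and $\cE$ are ${\cal O}_L(u^2+\varrho)$. Hence
$K^{\rm III}=K_{\rm irr}+u^{\rm I}V+{\cal O}_L(\varepsilon)$, where $u^{\rm I}$ is the coupling of $K^{\rm I}$.
The coupling is invariant under rescaling, and the first estimate follows.

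Write $\psi(\tau)-\psi(0)$ as the integral of the derivative. Then each term of $K_{\rm irr}$ either has degree
at least $4$, or has degree $2$ and contains a derivative. This costs a factor $1+2t$ in the norm, which the
exponential weight absorbs. Rescaling multiplies the norm of such a term by at most $16/L$. By \eqref{gram},
the contributions of $\EE R$ to $\varrho_+$ and $\varrho_+'$ are thus at most $C\varrho/L$ and $C\varrho'/L$.
The activity $B$ does not contribute to $\varrho'_+$.\hfill$\square$

\subsection{Proof of Theorem \ref{high}}

\noindent{\bf The flow.}
Fix $L$ so that $C/L\le1/4$ in Lemma \ref{step}, and iterate, starting from Lemma \ref{uv}. Choose a large
constant $A_1$, then a large constant $A_2$, then a small constant $u_\ast$. By induction, as long as
$u_j\le u_\ast$, one has $u_j\ge J/2$ and
\begin{gather}
\varrho_j\le A_1u_j(2^{-j}+u_j),\qquad\varrho_j'\le A_2u_j^2(2^{-j}+u_j),\label{rho}\\
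\frac1{u_{j+1}}=\frac1{u_j}-\log L+{\cal O}(2^{-j}+u_j).\nonumber
\end{gather}
After a bounded number of steps, $1/u_j$ decreases by at least $\frac12\log L$ per step. It follows that
$u_j\le2u_n$ for $j\le n$, and that $\sum_{j<n}u_j\le C\log(1/J)$. Therefore
$$
\frac1{u_n}=\frac1J-n\log L+{\cal O}\big(\log(1/J)\big),
$$
and the iteration can be continued as long as $n\log L\le1/J-C\log(1/J)$.

Fix a large number $M$ and stop when $\beta_n=\beta_0L^{-n}\in[M,ML)$. Let $p$ be large enough, independently of
$M$, and let $J^{-p}T_\ast\le T\le J^pU$ with $J$ small. The iteration then reaches this step. Moreover
$2^{-n}\le u_n$, and
\begin{equation}\label{un}
\frac1{u_n}=\log\frac T{T_\ast}+{\cal O}\big(\log(1/J)\big)\ge\frac12\log\frac T{T_\ast}.
\end{equation}
By \eqref{rho}, $\varrho_n\le Cu_n^2$ and $\varrho_n'\le Cu_n^3$.

For the remainder we use \eqref{wrap}. One has $\sum_{i\ge j}|\cE_i|\beta_i\le\kappa\beta_j/12$ if $u_\ast$ is small,
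and $\varrho_j+\|K_j\|^2\le C2^{n-j}u_n^2$. Since $\beta_0\ge J^{-p}$,
$$
\|\cW_n\|\le C\e^{-\kappa\beta_0/6}+Cu_n^2\sum_{k\ge1}2^k\e^{-\kappa ML^k/4}\le\frac CM\,u_n^2 .
$$

\noindent{\bf The last integration.}
We evaluate \eqref{rep} on the circle of length $\beta_n$, using \eqref{gram} with $L=\infty$. We need the
coefficient, per unit length, of the field $\psi_\up\propto\e^{-\i\omega\tau}$ and its conjugate. Here
$\omega=(2k+1)\pi/\beta_n$ with $k\ge0$ fixed, so that $\omega\le C_k/M$. There are five kinds of terms.
\begin{itemize}
\item The term linear in $u_nV$ has zero trace.
\item The term linear in the quadratic part of $R_n$ has a trace which vanishes on constant fields, by
\eqref{loc}. It contributes ${\cal O}(\omega\varrho_n)$.
\item The term quadratic in $u_nV$ is given by the trace of \eqref{B} with $\sC_{1,\infty}$ in place of
$\sC_{1,L}$. After division by $\Tr P=2$ it contributes $\frac3{16}u_n^2\hat\sC_{1,\infty}(\omega)$, and
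$\hat\sC_{1,\infty}(\omega)=\i\pi+{\cal O}(\omega)$.
\item The remainder $\cW_n$ contributes ${\cal O}(u_n^2/M)$.
\item All other terms are ${\cal O}_M(u_n^3)$.
\end{itemize}
The value at $\psi=0$ is $2+{\cal O}_M(u_n^2)$. The quantity $\gamma\hat G$ is dimensionless, so it is unaffected
by the rescalings. For $M$ large, depending on $k$, we obtain uniformly in the cutoff $a$
\begin{equation}\label{final}
\Big|\Gamma\hat G\big((2k+1)\i\pi T\big)-\frac{3\pi^2\i}{16}u_n^2\Big|\le\Big(\frac{C_k}M+C_Mu_n\Big)u_n^2 .
\end{equation}
Since \eqref{un} is also uniform in $a$, we can let $a\to0$.

\medskip\noindent{\bf Part (1).} Take $k=0$ and $M$ fixed in \eqref{final}, and use \eqref{un} and \eqref{theta}.

\medskip\noindent{\bf Part (2).} Under the hypothesis, $u_n\log(T/T_\ast)\to1$. Let $J\to0$ and then $M\to\infty$
in \eqref{final}. The Herglotz functions $z\mapsto\log^2(T/T_\ast)\,\Gamma\hat G(Tz)$ converge to
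$3\pi^2\i/16$ at each of the points $(2k+1)\i\pi$. These points violate the Blaschke condition, so the convergence
holds in the whole upper half-plane. By Lemma \ref{kubo}, the measures $\log^2(T/T_\ast)\,\cT(Tx)\,\d x$ then
converge vaguely to $\frac{3\pi^2}{16}\,\d x$, and their integrals against $(1+x^2)^{-1}$ stay bounded.
Integrating them against $1/(4\cosh^2(x/2))$ gives the claim.

\section{Conclusions and open problems}\label{concl}

We have shown that a Coulomb blockaded Anderson dot becomes perfectly transparent at low temperature, and that it
does so at the scale $U\e^{-\pi U/8\Gamma}$ predicted by scaling theory. The same exponent appears in two unrelated
ways. It is the blow-up time of the inequality \eqref{closed}, and it is the length of the weak coupling flow.

Our bounds leave a window of width ${\cal O}(\log(U/\Gamma))$ in $\log T$ around $T_\ast$. In particular, we do not
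prove the prefactor $\sqrt J$ of the Kondo temperature, nor the existence of a universal crossover function inside
this window. The exponent $c$ in Theorem \ref{low} is also not optimal, since Fermi liquid theory predicts $2$.

The proof of Theorem \ref{low} uses the wide band limit through Cauchy's formula, and it uses particle-hole symmetry.
Extending it to finite bands and to a detuned level would give the whole Kondo plateau. Finally, our results concern
linear response. At finite bias the Kondo effect is expected to be cut off by the spin relaxation which the current
itself produces. Proving this requires a real time version of the renormalization map.

\end{document}
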